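\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{problem}[equation]{Problem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}

\title{On the sponge problem of Guth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every bounded open subset of $\R^n$ of volume $V$ has a smooth expanding embedding into a ball of radius $C_nV^{1/n}$. This answers the sponge problem of Guth in every dimension. As an application, a thick knot, graph or complex can be isotoped, with no loss of thickness, into a ball of volume comparable to its own. The proof uses a principle resembling one in the solution of the energy image density conjecture by Eriksson-Bique and Murugan: on a small set, a uniformly small Lipschitz perturbation of the identity can change the derivative in one direction. We turn this one direction into all $n$ by means of a convex potential and an induction on the dimension.
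\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and overview}
A sponge is mostly air, and it can be squeezed into a region not much larger than the material it is made of. This paper proves that the same holds for any bounded open set in Euclidean space, even if no curve in the set is allowed to become shorter.

\begin{definition}
Let $U\subset\R^n$ be open. A smooth embedding $f:U\to\R^n$ is \emph{expanding} if $|Df(x)v|\ge|v|$ for all $x\in U$ and $v\in\R^n$.
\end{definition}

The following question was raised by Guth in connection with his width-volume inequality; see \cite{Gu1,Gu2}.

\begin{problem}[Sponge problem]\label{p:sponge}
Is there $\varepsilon_n>0$ such that every bounded open set $U\subset\R^n$ of volume less than $\varepsilon_n$ has an expanding embedding into the unit ball?
\end{problem}

Our main result says that there is.

\begin{theorem}\label{t:main}
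For each $n\ge2$ there is a constant $C_n$ such that every nonempty bounded open set $U\subset\R^n$ has an expanding embedding into a ball of radius $C_n|U|^{1/n}$.
\end{theorem}

Expanding embeddings do not decrease volume, so the radius is optimal up to the value of $C_n$. Nothing is assumed about the topology, the boundary or the diameter of $U$. We do not treat unbounded sets, and we make no attempt to estimate $C_n$.

We discuss some related work. The width-volume inequality \cite{Gu1} states that $U$ can be swept out by relative $k$-cycles of mass at most $C|U|^{k/n}$. It is a consequence of Theorem \ref{t:main}, since a sweepout of a ball can be pulled back by an expanding embedding. In the plane, Alberti, Cs\"ornyei and Preiss \cite{ACP} covered sets of small area by Lipschitz strips of small total width. Fischer and Kneuss \cite{FK} and Basu, Sidoravicius and Sly \cite{BSS} constructed planar bi-Lipschitz maps that increase the area of a given set. Recently G\'asp\'ar \cite{Ga} solved Laczkovich's problem by mapping every set of positive measure in $\R^n$ onto a cube with a Lipschitz map.

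These constructions control a Jacobian, or the derivative in a single direction. Problem \ref{p:sponge} asks for control of the smallest singular value at every point, so that a long thin tube, for instance, has to be coiled. We know of no earlier solution, even for $n=2$.

\subsection{Outline of the proof}
One ingredient resembles the mechanism used by Eriksson-Bique and Murugan \cite{EM} to prove the energy image density conjecture. By \cite{AM,DR}, a singular measure has at almost every point a direction that is missing from its decomposability bundle. In \cite[\S3.3]{EM} this direction is used to approximate a linear function by $1$-Lipschitz functions that are almost flat on part of the singular set. In \cite[\S5.3]{EM} it gives maps close to the identity whose Jacobian drops there.

We need a similar phenomenon on the whole of an open set $\Omega$ of small measure, with a sharp bound. Lemma \ref{l:potential} gives a convex function $w$ with $|\nabla w|\le C|\Omega|^{1/n}$ such that $x-\nabla w(x)$ is $1$-Lipschitz and degenerate on $\Omega$. We use the perturbation with the opposite sign. The map $x+M\nabla w(x)$ contracts nothing, and at almost every point of $\Omega$ it stretches one direction by the factor $1+M$.

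One direction gives enough room to expand a set $S$ by a given factor $K$ in all directions. We divide a neighborhood of $S$ into convex cells, chosen so that $S$ is very sparse in each of them. Then we make three moves.
\begin{enumerate}[1.]
\item \emph{Cut.} Where $S$ crosses a wall between two cells, we draw it out into a cylinder. We expand the cross-section enormously, by induction on the dimension.
\item \emph{Separate.} We slide the cells far apart along the stretched direction, using the gradient of a convex function that is affine on each cell.
\item \emph{Inflate.} We enlarge each cell by a homothety.
\end{enumerate}
This moves points by at most $K^N|S|^{1/n}$, which is far from the optimal $K|S|^{1/n}$. To obtain the optimal bound we repeat the step with decreasing values of $K$. Let $\lambda$ be the expansion still owed at a point. We keep track of $\int\lambda^q$ with $n-1<q<n$. Since $q>n-1$, the cylinders contribute almost nothing to this integral. Since $q<n$, the early steps are cheap compared with the last ones.

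\subsection{Extensions and applications}
The proof gives more than Theorem \ref{t:main}. A compact set $A$ can be expanded by any factor $\Lambda$ by an isotopy of $\R^n$ that contracts almost nothing and moves points by $O(\Lambda|A|^{1/n})$; see Theorem \ref{t:compact}. Consequently the two usual measures of the size of a thick embedding, the volume of its neighborhood and the volume of a ball containing it, have comparable infima in each isotopy class (Corollary \ref{c:thick}).

\subsection{Outline of the paper}
In \S\ref{s:iso} we fix terminology and state the expansion step. In \S\ref{s:convex} we construct the convex potential and the cells. The expansion step and the theorems are proved in \S\ref{s:proofs}, and \S\ref{s:app} contains the application.

\subsection*{Notation}
We fix $n\ge2$ and $q=n-\frac12$, and work in $\R^d$ with $1\le d\le n$. The letters $C$ and $N$ denote positive constants that depend only on $n$ and may change from line to line. ``Large'' and ``small'' also depend only on $n$, unless we say otherwise. We write $|A|$ for Lebesgue measure and $\|\cdot\|$ for the operator norm. A \emph{measure} is a finite Borel measure that is absolutely continuous with respect to Lebesgue measure.

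\section{Background on isotopies}\label{s:iso}

\subsection{Contraction, cost and speed}
For a smooth local diffeomorphism $F$ put
\[
\kappa_F=\|(DF)^{-1}\|,\qquad J_F=|\det DF|,\qquad W_F=\kappa_F^{\,q}J_F .
\]
Thus an embedding is expanding when $\kappa_F\le1$. We have $\kappa_{G\circ F}\le(\kappa_G\circ F)\kappa_F$, and likewise for $J$ and $W$.

An \emph{isotopy} $F$ is a smooth family $(F_t)_{t\in[0,1]}$ of diffeomorphisms of $\R^d$ with $F_0=\mathrm{id}$. Its \emph{speed} is $\sup_{t,x}|\partial_tF_t(x)|$, and we put $J_F^*=\max_tJ_{F_t}\ge1$. The \emph{concatenation} of $F$ and $G$ runs through $F_t$ and then through $G_t\circ F_1$. Its $J^*$ is at most $(J_G^*\circ F_1)J_F^*$. A concatenation of finitely many isotopies can be parametrized smoothly so that its speed is at most twice the sum of their speeds.

\begin{lemma}\label{l:time}
Let $F$ be an isotopy of speed at most $v$ with $\kappa_{F_t}\le2$. Let $\theta:\R^d\to[0,1]$ be smooth with $v|\nabla\theta|\le\tau\le\frac14$. Then $F^\theta_t(x)=F_{t\theta(x)}(x)$ is an isotopy of speed at most $v$, and
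\[
\kappa_{F_t^\theta}(x)\le(1+4\tau)\,\kappa_{F_{t\theta(x)}}(x),\qquad J^*_{F^\theta}\le2J_F^* .
\]
\end{lemma}

\begin{proof}
With $s=t\theta(x)$, we have $DF_t^\theta(x)=DF_s(x)(I+X)$, where the matrix $X=t\,DF_s(x)^{-1}\partial_sF_s(x)\otimes\nabla\theta(x)$ has rank at most one and norm at most $2\tau$. This gives the estimates. The map $F_t^\theta$ is a local diffeomorphism at bounded distance from the identity. It is therefore proper, and hence a diffeomorphism.
\end{proof}

\subsection{The expansion step}
Most of the paper is devoted to the following statement.

\begin{proposition}\label{p:step}
Let $1\le d\le n$ and let $K$ be large. Let $S\subset\R^d$ be compact with $|S|<\rho^d$, where $\rho>0$, and let $\mu$ be a measure. Then there are an isotopy $F$ and a Borel function $c\ge1$ such that:
\begin{enumerate}[(a)]
\item $\kappa_{F_t}\le1+K^{-1}$ on $\R^d$ for all $t$;
\item $F$ has speed at most $K^N\rho$, and $J_F^*\le K^Nc$ on $\R^d$;
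\item $\kappa_{F_1}\le K^{-1}$ and $W_{F_1}\le K^{d-q}c$ on $S$;
\item $\int c\,d\mu\le(1+K^{-1})\,\mu(\R^d)$.
\end{enumerate}
\end{proposition}

\begin{remark}\label{r:two}
We may replace $c$ by $\max\{1,K^{-N}J_F^*,K^{q-d}W_{F_1}\one_S\}$, so $c$ can be taken locally bounded. Also, suppose that $c\ge1$, that $\mu=\mu'+\mu''$ is a sum of two probability measures, and that $\int c\,d\mu\le(1+\tau)\mu(\R^d)$. Then $\int c\,d\mu'$ and $\int c\,d\mu''$ are at most $1+2\tau$. So a conclusion of type (d) can be had for two measures at once, at the price of doubling the error.
\end{remark}

\section{Convex potentials for sets of small measure}\label{s:convex}

\subsection{A direction that can be stretched}
We use two classical theorems.
\begin{itemize}
\item (Brenier \cite{Br}) If $\mu_0,\mu_1$ are compactly supported measures of equal mass, there is a convex function $v$ with $(\nabla v)_*\mu_0=\mu_1$.
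\item (Moreau \cite{Mo}) If $\psi:\R^d\to\R$ is convex, then $w(x)=\min_y\big(\psi(y)+\frac12|x-y|^2\big)$ is convex and $\nabla w$ is $1$-Lipschitz. Moreover $\nabla w(x)=x-y$ if and only if $x-y\in\partial\psi(y)$.
\end{itemize}
The next proof combines the double envelope of Lasry and Lions \cite{LL} with the contact argument of the Alexandrov--Bakelman--Pucci estimate. Proximal maps also underlie \cite{Ga}, and we make no claim of novelty for this lemma.

\begin{lemma}\label{l:potential}
Let $\Omega\subset\R^d$ be nonempty, bounded and open. There is a convex function $w\in C^{1,1}(\R^d)$ such that $|\nabla w|\le C|\Omega|^{1/d}$, $0\le D^2w\le I$ a.e., and $\|D^2w\|=1$ a.e.\ in $\Omega$.
\end{lemma}

\begin{proof}
Let $|B(0,r_0)|=3^d|\Omega|$. Take a convex $v$ whose gradient pushes $3^d\one_\Omega\,dx$ forward to $\one_{B(0,r_0)}\,dx$. Replacing $v$ by the supremum of its tangent planes of slope at most $r_0$, we may assume that $v$ is $r_0$-Lipschitz on $\R^d$. The function
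\[
\psi(y)=\max_h\big(v(y+h)-\tfrac12|h|^2\big)
\]
is convex and $r_0$-Lipschitz. Let $w$ be its Moreau envelope. Only the last assertion remains to be proved.

Fix $x\in\Omega$ and put $y=x-\nabla w(x)$. Let $h$ attain the maximum defining $\psi(y)$, and put $z=y+h$. Maximality and convexity give
\begin{equation}\label{e:touch}
0\le v(z')-v(z)-\langle h,z'-z\rangle\le\tfrac12|z'-z|^2\qquad\text{for all }z'.
\end{equation}
Hence $|\nabla v-h|\le2s$ a.e.\ on $B(z,s)$. If $B(z,s)\subset\Omega$, this gives $3^d|B(z,s)|\le|B(h,2s)|$, which is false. Thus $z\notin\Omega$, and in particular $z\ne x$.

By \eqref{e:touch}, $\psi(y')\ge v(y'+h)-\frac12|h|^2\ge\psi(y)+\langle h,y'-y\rangle$. So the convex set $\partial\psi(y)$ contains both $z-y$ and $x-y$. Therefore $\nabla w(x')=x'-y$ for all $x'\in[x,z]$. If $\nabla w$ is differentiable at $x$, then $D^2w(x)(z-x)=z-x$.
\end{proof}

\begin{lemma}\label{l:smooth}
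Let $\Omega$ be as above, let $S\subset\Omega$ be nonempty and compact, and let $M$ be large. Put $\ell(x)=M^{-5}\dist(x,\Omega^c)$. There is a smooth function $u$ on $\R^d$ with
\[
\tfrac12I\le D^2u\le2MI,\qquad|\nabla u(x)-x|\le CM|\Omega|^{1/d},
\]
such that for $x\in S$ and $|y-x|\le M\ell(x)$,
\begin{equation}\label{e:slow}
\|D^2u(x)\|\ge\frac M{2d},\qquad\tfrac45D^2u(x)\le D^2u(y)\le\tfrac65D^2u(x).
\end{equation}
\end{lemma}

\begin{proof}
There is a smooth function $\Delta$, comparable to $\dist(\cdot,\Omega^c)+\dist(S,\Omega^c)$, with $|\nabla\Delta|\le C$ and $\|D^2\Delta\|\le C/\Delta$. Indeed, take the regularized distance \cite[Ch.~VI, Theorem~2]{St} to $\Omega^c\times\{0\}$ in $\R^{d+1}$, and restrict it to the hyperplane at height $\dist(S,\Omega^c)$.

Put $r=M^{-2}\Delta$. Let $\varphi\ge0$ be an even mollifier supported in $B(0,1)$. With $w$ from Lemma \ref{l:potential}, define
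\[
\tilde w(x)=\int w(x+r(x)z)\varphi(z)\,dz,\qquad H(x)=\int D^2w(x+r(x)z)\varphi(z)\,dz .
\]
Moving the variable $x$ into the kernel shows that $\tilde w$ and $H$ are smooth and that $|\nabla H|\le C/r$. Also $0\le H\le I$. For $x\in S$ we have $B(x,r(x))\subset\Omega$, so the trace of $H(x)$ is at least $1$.

The chain rule gives $|\nabla\tilde w|\le2\sup|\nabla w|$ and
\[
D^2\tilde w(x)=H(x)+O(|\nabla r|)+D^2r(x)\int\langle\nabla w(x+r(x)z),z\rangle\varphi(z)\,dz .
\]
The last integral is $O(r)$, because $\varphi$ is even and $\nabla w$ is $1$-Lipschitz. So $D^2\tilde w=H+O(M^{-2})$. Let $u(x)=\frac12|x|^2+M\tilde w(x)$. Then $D^2u=I+MH+O(M^{-1})$. For $x,y$ as in \eqref{e:slow} we have $M\|H(y)-H(x)\|\le CM^2\ell(x)/r(x)\le C/M$. All the assertions follow.
\end{proof}

\subsection{Cells that can be pulled apart}
For large $K$ put
\begin{equation}\label{e:param}
R=K^6,\qquad M=R^{2d+3},\qquad\delta=M^{-4n}.
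\end{equation}
If $E$ is an ellipsoid, $aE$ denotes its dilate about its center.

\begin{lemma}\label{l:cells}
Let $S,\Omega,\ell$ be as in Lemma \ref{l:smooth}, with $M$ as in \eqref{e:param}. There are finitely many closed ellipsoids $E_j$ with centers $x_j\in S$, points $z_j\in E_j$ and $p_j\in\R^d$, open sets $P_j\subset8E_j$, compact sets $D_{ij}\subset9E_j$ each lying in a hyperplane, and a smooth function $\tilde u$, with the following properties. Here $\ell_j=\ell(x_j)$.
\begin{enumerate}[(a)]
\item $\overline B(x_j,\ell_j/\sqrt{2M})\subset E_j\subset\overline B(x_j,\sqrt2\,\ell_j)$ and $S\subset\bigcup_j3E_j$. Each $10E_j$ meets at most $C$ of the sets $10E_i$, and for these $\ell_i\le2\ell_j$. For each $j$ there are at most $C$ sets $D_{ij}$.
\item $|p_i-p_j|\ge R(\ell_i+\ell_j)$ and $\langle p_i-p_j,z_i-z_j\rangle\ge0$ for $i\ne j$.
\item $\nabla\tilde u=p_j$ on $P_j$. On $\R^d$ we have $0\le D^2\tilde u\le CM^3\delta^{-1}I$ and $|\nabla\tilde u(x)-x|\le CM|\Omega|^{1/d}$.
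\item Each point of $\bigcup_j4E_j$ lies in some $P_j$, or within distance $\delta\ell_j/M$ of some $D_{ij}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The ellipsoids.} Take $u$ from Lemma \ref{l:smooth}. For $x\in S$ put $|v|_x=\langle D^2u(x)v,v\rangle^{1/2}$ and $E(x)=\{y:|y-x|_x\le\ell(x)\}$. Call $x,x'\in S$ \emph{close} if $|x-x'|\le M\max\{\ell(x),\ell(x')\}$. For close points the ratio of $\ell(x)$ and $\ell(x')$ is $1+O(M^{-4})$. By \eqref{e:slow}, the norms $|\cdot|_x/\ell(x)$ and $|\cdot|_{x'}/\ell(x')$ then differ by a factor of at most $\frac65$.

Choose a maximal family of pairwise disjoint ellipsoids $E_j=E(x_j)$. It is finite, since $\ell$ is bounded below on $S$. Every $E(x)$ meets some $E_j$, so $S\subset\bigcup3E_j$. If $1\le a\le\sqrt M$ and $aE_i$ meets $aE_j$, then $x_i$ and $x_j$ are close and $E_i\subset4aE_j$. Comparing volumes, we obtain
\begin{equation}\label{e:count}
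\#\{i:aE_i\cap aE_j\ne\emptyset\}\le Ca^d\qquad(1\le a\le\sqrt M).
\end{equation}

\emph{The slopes.} We choose the points $z_j$ one at a time and put $p_j=\nabla u(z_j)$. The second part of (b) then holds by convexity. Let $e$ be a unit eigenvector of $D^2u(x_j)$ with eigenvalue $\lambda\ge M/(2d)$. The candidates for $z_j$ are the points $z=x_j+se$ with $|s|\le\ell_j/\sqrt\lambda$. An earlier index $i$ \emph{forbids} $z$ if $|\nabla u(z)-p_i|<R(\ell_i+\ell_j)$.

Suppose that $i$ forbids $z$. Since $D^2u\ge\frac12I$, we have $|z-z_i|\le2R(\ell_i+\ell_j)$, so $x_i$ and $x_j$ are close. By \eqref{e:slow},
\[
|z-z_i|_{x_j}^2\le\tfrac54\langle\nabla u(z)-p_i,z-z_i\rangle\le CR^2\ell_j^2 .
\]
By \eqref{e:count}, at most $CR^d$ indices $i$ forbid any candidate. Since $\frac d{ds}\langle\nabla u(x_j+se),e\rangle\ge\frac45\lambda$, each of them forbids a set of $s$ of length at most $CR\ell_j/\lambda$. As $\sqrt\lambda\ge R^{d+3/2}/C$, the total $CR^{d+1}\ell_j/\lambda$ is less than $2\ell_j/\sqrt\lambda$. So some candidate remains, which proves (b).

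\emph{The cells.} Put $\pi_j(y)=u(z_j)+\langle p_j,y-z_j\rangle+16\ell_j^2$. Taylor's formula, \eqref{e:slow} and convexity give
\begin{equation}\label{e:planes}
\pi_j\ge u+\ell_j^2\ \text{ on }4E_j,\qquad\pi_j\le u-\ell_j^2\ \text{ outside }8E_j .
\end{equation}
We take a regularized maximum of $u$ and the $\pi_j$. Fix a smooth convex function $g$ with $g(t)=|t|/2$ for $|t|\ge1$. Put $\eta_j=\delta\ell_j^2/M$ and $u_0=u$, and define successively
\[
u_j=\frac{u_{j-1}+\pi_j}2+\eta_j\,g\Big(\frac{u_{j-1}-\pi_j}{\eta_j}\Big).
\]
Let $\tilde u$ be the last of these functions. Each $u_j$ is smooth and convex. It lies between $\max\{u_{j-1},\pi_j\}$ and $\max\{u_{j-1},\pi_j\}+\eta_j$, and it equals this maximum where $|u_{j-1}-\pi_j|\ge\eta_j$.

By \eqref{e:planes}, the $j$th step changes nothing outside $8E_j$. So at most $C$ steps affect a given point $y$, and they have comparable $\ell_j$. At each of these steps the new gradient is a convex combination of the old gradient and $p_j$, and $|p_j-\nabla u(y)|\le CM\ell_j$. The norm of the Hessian increases by at most $CM^2\ell_j^2/\eta_j=CM^3/\delta$. Since $\ell_j\le C|\Omega|^{1/d}$, we obtain the bounds in (c). Moreover, if $C_0$ is a sufficiently large constant, then $\tilde u=\pi_j$ on
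\[
P_j=\Big\{\pi_j>\max\{u,\max_{i\ne j}\pi_i\}+C_0\eta_j\Big\}\subset8E_j .
\]

\emph{The walls.} For $i\ne j$ with $8E_i\cap8E_j\ne\emptyset$ put $D_{ij}=\{\pi_i=\pi_j\}\cap9E_j$, and discard the empty sets. Now (a) follows from \eqref{e:count}.

Let $y\in4E_k$, and let $j$ maximize $\pi_j(y)$. By \eqref{e:planes}, $y\in8E_j$ and $\pi_j(y)\ge u(y)+\ell_k^2\ge u(y)+\ell_j^2/4$. If $y\notin P_j$, there is $i\ne j$ with $\pi_i(y)\ge\pi_j(y)-C_0\eta_j>u(y)$. Then $y\in8E_i$. The distance from $y$ to $\{\pi_i=\pi_j\}$ is at most $C_0\eta_j/|p_i-p_j|\le\delta\ell_j/M$, and the nearest point lies in $9E_j$. This proves (d).
\end{proof}

\section{Proofs of the main results}\label{s:proofs}

\subsection{Cutting along a wall}
The induction on the dimension enters only through the next lemma. In it, $\delta$ is any small positive number.

\begin{lemma}\label{l:cut}
Let $2\le d\le n$, and assume Proposition \ref{p:step} in dimension $d-1$. There is $N_1=N_1(n)$ with the following property. Let $D$ be a nonempty compact subset of a hyperplane in $\R^d$, let $\omega>0$, and put $Z=\{\dist(\cdot,D)\le4\omega\}$. Let $S\subset Z$ be compact with $|S|\le\delta^{N_1}\omega^d$, and let $\mu$ be a measure on $Z$. Then there are an isotopy $G$, supported in the interior of $Z$, and a Borel function $c\ge1$ on $Z$ such that:
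\begin{enumerate}[(a)]
\item $\kappa_{G_t}\le1+C\delta$, the speed is at most $C\delta\omega$, and $J_G^*\le\delta^{-N_1}c$ on $Z$;
\item $W_{G_1}\le c$ on $S$;
\item if $z\in S$ and $\dist(G_1(z),D)\le\delta\omega$, then $\kappa_{G_1}(z)\le\delta$ and $W_{G_1}(z)\le\delta^{d+1}c(z)$;
\item $\int c\,d\mu\le(1+C\delta)\mu(Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\omega=1$, that $\mu=m\,dx\,ds$ is a probability measure, and that $D\subset\R^{d-1}\times\{0\}$, with coordinates $(x,s)$. Let $N_0$ be the exponent in Proposition \ref{p:step} for dimension $d-1$. Put
\[
L=\delta^{-2d-4},\qquad\gamma=\delta^2L^{-N_0}.
\]

\emph{The cross-section.} By Fubini's theorem and Markov's inequality, there is $s_0\in(-\delta,\delta)$ with the following three properties.
\begin{itemize}
\item The slice $\{x:(x,s_0)\in S\}$ has measure at most $2\delta^{N_1-1}$.
\item The measure $\mu'=m(x,s_0)\,dx$ has mass at most $2/\delta$.
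\item The point $s_0$ is a Lebesgue point of $s\mapsto m(\cdot,s)\in L^1(\R^{d-1})$.
\end{itemize}
Let $S'$ be a compact neighborhood of the slice, of measure less than $3\delta^{N_1-1}$. Apply Proposition \ref{p:step} to $S'$ and $\mu'$, with $L$ in place of $K$. We obtain an isotopy $f$ of $\R^{d-1}$ and a locally bounded function $c'$ with $\int c'\,d\mu'\le4/\delta$. If $N_1$ is large enough, the speed of $f$ is at most $\delta\gamma$.

Next take $\varepsilon>0$ small, depending on all of these objects. In particular, $x\in S'$ whenever $(x,s)\in S$ and $|s-s_0|\le\varepsilon$.

\emph{The isotopy.} Let $h:\R^{d-1}\to[0,4\delta]$ be smooth with $|\nabla h|\le C\delta$, equal to $4\delta$ where $\dist(x,D)\le\frac12$, and zero where $\dist(x,D)\ge1$. Let $\beta$ be smooth and odd, supported in $[-2,2]$, with $|\beta|\le2$ and
\[
\beta(s)=s/\varepsilon\ \text{ on }[0,\varepsilon],\qquad0\le\beta'\le1/\varepsilon\ \text{ on }[\varepsilon,\varepsilon+\varepsilon^2],\qquad|\beta'|\le1\ \text{ on }[\varepsilon+\varepsilon^2,\infty).
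\]
Define
\[
\Gamma_t(x,s)=\big(x,\ s+th(x)\beta(s-s_0)\big).
\]
The $s$-derivative of the last component is at least $1-4\delta$, and its $x$-gradient is $O(\delta)$. So $\Gamma$ is an isotopy of speed at most $C\delta$ with $\kappa_{\Gamma_t}\le1+C\delta$. The map $\Gamma_1$ stretches the layer $|s-s_0|\le\varepsilon$ by the factor $b(x)=1+h(x)/\varepsilon$ onto the region $|s-s_0|\le h(x)+\varepsilon$.

Fix a smooth $\zeta:\R\to[0,1]$ that is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Put
\[
\theta(x,s)=\zeta\Big(\frac{h(x)-(s-s_0)}\gamma\Big)\,\zeta\Big(\frac{h(x)+(s-s_0)}\gamma\Big),\qquad T_t(x,s)=\big(f_{t\theta(x,s)}(x),s\big).
\]
Then $\theta=0$ where $|s-s_0|\ge h(x)$, and $\theta=1$ where $|s-s_0|\le h(x)-\gamma$. Also $|\nabla\theta|\le C/\gamma$. By Lemma \ref{l:time}, applied to $f_t\times\mathrm{id}$, the family $T$ is an isotopy with $\kappa_{T_t}\le1+C\delta$ and $J_T^*(x,s)\le2L^{N_0}c'(x)$.

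Let $G$ be the concatenation of $\Gamma$ and $T$. It has the required support and speed, and $\kappa_{G_t}\le1+C\delta$.

\emph{Pointwise estimates.} Put
\begin{gather*}
\Sigma=\{\dist(x,D)\le1,\ |s-s_0|\le\varepsilon+\varepsilon^2\},\\
X=\{b(x)|s-s_0|<h(x)-\gamma\},\qquad Y=\Sigma\setminus X .
\end{gather*}
Points outside $\Sigma$ are not affected by $T$, so there $J_G^*$ and $W_{G_1}$ are at most $1+C\delta$. On $\Sigma$ we have $J_G^*\le2L^{N_0}bc'$ and $W_{G_1}\le CL^{N_0}bc'$.

On the open set $X\subset\Sigma$,
\[
G_1(x,s)=\big(f_1(x),\ s_0+b(x)(s-s_0)\big),\qquad b\ge\gamma/\varepsilon,\qquad|s-s_0|\,|\nabla b|\le C\delta .
\]
Inverting the derivative gives $\kappa_{G_1}\le\kappa_{f_1}+C\varepsilon/\gamma$. This is at most $2\kappa_{f_1}$ for small $\varepsilon$, because $\kappa_{f_1}$ is bounded below on compact sets. Since $q-(d-1)\ge\frac12$, on $S\cap X$ we obtain
\[
\kappa_{G_1}\le2/L\le\delta,\qquad W_{G_1}\le2^qb\,W_{f_1}\le2^qL^{-1/2}bc'=2^q\delta^{d+2}bc' .
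\]
Suppose that $\dist(G_1(x,s),D)\le\delta$. Since $T_1$ moves points by at most $\delta\gamma$ and preserves the last coordinate, $h(x)=4\delta$, and the last coordinate of $\Gamma_1(x,s)$ is within $2\delta$ of $s_0$. So $(x,s)\in X$. Consequently, for $N_1$ large, (a), (b) and (c) hold with
\[
c=1+C\delta+C\,bc'\big(\delta\one_X+L^{N_0}\one_Y\big).
\]

\emph{The integral.} For each $x$, the vertical section of $X$ has length at most $8\delta/b(x)$. That of $Y$ has length at most $2(\gamma+\varepsilon)/b(x)+2\varepsilon^2\le3\gamma/b(x)$. So the integral of the last term of $c$ against $m(x,s_0)\,dx\,ds$ is at most
\[
C(\delta^2+L^{N_0}\gamma)\int c'\,d\mu'\le C\delta .
\]
This term is supported in $\Sigma$ and is $O(1/\varepsilon)$ as $\varepsilon\to0$. Since $s_0$ is a Lebesgue point, replacing $m(x,s_0)$ by $m(x,s)$ changes its integral by $o(1)$. This proves (d).
\end{proof}

\subsection{Proof of the expansion step}

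\begin{proof}[Proof of Proposition \ref{p:step}]
For $d=1$, take a smooth $\psi$ with $\one_S\le\psi\le1$ and $\int\psi\le\rho$. Put $F_t(x)=x+t(K-1)\int_{-\infty}^x\psi$ and $c=1$.

Now let $d\ge2$ and $S\ne\emptyset$, and assume the proposition in dimension $d-1$. Take $R,M,\delta$ from \eqref{e:param}, and put $\alpha=K^{-2}$. Let $\vartheta$ be a power of $\delta$ with exponent depending only on $n$, to be fixed below.

Choose a bounded open set $O\supset S$ with $|O|<\rho^d$. Let $\Omega$ be the union of the open balls $B$ with $|O\cap B|>\vartheta|B|$. Then $\Omega$ is a bounded open set containing $S$, and $|\Omega|\le5^d\rho^d/\vartheta$ by Vitali's lemma. In particular
\begin{equation}\label{e:Omega}
|\Omega|^{1/d}\le K^N\rho .
\end{equation}
Apply Lemma \ref{l:cells}. Put $\omega_j=\ell_j/(8\sqrt M)$ and $Z_{ij}=\{\dist(\cdot,D_{ij})\le4\omega_j\}\subset10E_j$. The ball $B(x_j,2\dist(x_j,\Omega^c))$ contains $10E_j$ and is not contained in $\Omega$. Hence
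\begin{equation}\label{e:sparse}
|S\cap10E_j|\le C\vartheta M^{6d}\omega_j^d .
\end{equation}

\emph{Step 1: cutting.} By Lemma \ref{l:cells}(a), we can color the pairs $(i,j)$ with $n_0=n_0(n)$ colors so that sets $Z_{ij}$ of the same color are disjoint. Put $\delta_k=\delta C_1^{-k}$, where $C_1$ is a large constant. Start with $S_0=S$ and $\mu_0=\mu$.

For $k=1,\dots,n_0$ and for each pair $(i,j)$ of color $k$, apply Lemma \ref{l:cut} with $D_{ij}$, $\omega_j$, $\delta_k$ and the set $S_{k-1}\cap Z_{ij}$. By Remark \ref{r:two} we can use two measures at once: the restriction of $\mu_{k-1}$ to $Z_{ij}$, and Lebesgue measure on $S_{k-1}\cap Z_{ij}$. Combine the results into one isotopy $G^k$ and one function $c_k$, with $c_k=1$ outside these sets $Z_{ij}$. Put
\[
S_k=G_1^k(S_{k-1}),\qquad\mu_k=(G_1^k)_*(c_k\mu_{k-1}).
\]

We must check the smallness hypothesis of Lemma \ref{l:cut}. By parts (a) and (d) of that lemma, $G_1^k$ multiplies the volume of $S_{k-1}\cap Z_{ij}$ by at most $2\delta_k^{-N_1}$. By Lemma \ref{l:cells}(a), each color therefore multiplies $\max_j|S_k\cap10E_j|/\omega_j^d$ by at most $C\delta^{-N_1}$. In view of \eqref{e:sparse}, the hypothesis holds at every stage if $\vartheta=\delta^{(n_0+1)N_1+2}$ and $K$ is large.

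Let $G$ be the concatenation of $G^1,\dots,G^{n_0}$. For $z\in\R^d$, let $z^k$ be its position after the $k$th color, with $z^0=z$. Put $\bar c(z)=\prod_kc_k(z^{k-1})$. Then
\begin{equation}\label{e:G}
\begin{gathered}
\kappa_{G_t}\le1+C\delta,\qquad J_G^*\le K^N\bar c,\qquad W_{G_1}\le\bar c\ \text{ on }S,\\
\int\bar c\,d\mu=\mu_{n_0}(\R^d)\le(1+C\delta)\mu(\R^d).
\end{gathered}
\end{equation}
The speed of $G$ is at most $C\max_j\omega_j$. If one of $z^{k-1},z^k$ lies in $10E_j$, then $|z^k-z^{k-1}|\le C\delta_k\omega_j$, by Lemma \ref{l:cells}(a). It follows that $G_1(S)\subset\bigcup4E_j$.

We claim that every $z\in S$ satisfies one of the following:
\begin{equation}\label{e:alt}
G_1(z)\in P_j\ \text{ for some }j,\qquad\text{or}\qquad\kappa_{G_1}(z)\le2\delta\ \text{ and }\ W_{G_1}(z)\le\delta^{d+1}\bar c(z).
\end{equation}
Suppose that the first alternative fails. By Lemma \ref{l:cells}(d), $G_1(z)$ is within distance $\delta\ell_j/M\le\frac12\delta_{n_0}\omega_j$ of some $D_{ij}$. Let $k$ be the color of $(i,j)$. Tracing the point back through the later colors moves it by at most $C\omega_j\sum_{l>k}\delta_l$, which is at most $\frac12\delta_k\omega_j$ if $C_1$ is large. Thus $\dist(z^k,D_{ij})\le\delta_k\omega_j$. Lemma \ref{l:cut}(c) applies at color $k$, and parts (a) and (b) apply at the other colors. This proves \eqref{e:alt}.

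\emph{Step 2: separating.} Put
\[
\Phi_t(x)=(1-t\alpha)x+t\alpha\nabla\tilde u(x).
\]
By Lemma \ref{l:cells}(c), $D\Phi_t$ is symmetric and $(1-\alpha)I\le D\Phi_t\le CM^3\delta^{-1}I$. So $\Phi$ is an isotopy, and its speed is at most $CM|\Omega|^{1/d}$. On $P_j$ we have $\Phi_1(x)=(1-\alpha)x+\alpha p_j$. Hence
\[
\Phi_1(P_j)\subset B(y_j,13\ell_j),\qquad\text{where }y_j=(1-\alpha)z_j+\alpha p_j .
\]
By Lemma \ref{l:cells}(b), $|y_i-y_j|\ge\alpha|p_i-p_j|\ge K^4(\ell_i+\ell_j)$. So the balls $B(y_j,K^4\ell_j)$ are disjoint.

\emph{Step 3: inflating.} Put $Q=K(1+\alpha)/(1-\alpha)\le2K$. Choose smooth functions $\xi_j:[0,\infty)\to[0,30K\ell_j]$ such that
\[
\xi_j(s)=(Q-1)s\ \text{ for }s\le13\ell_j,\qquad-\alpha\le\xi_j'\le Q,\qquad\xi_j(s)=0\ \text{ for }s\ge\tfrac12K^4\ell_j .
\]
This is possible because $30K/\alpha=30K^3$ is much smaller than $K^4$. Define
\[
\Psi_t(y)=y+t\sum_j\xi_j(|y-y_j|)\frac{y-y_j}{|y-y_j|}.
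\]
The terms have disjoint supports, and the singular values of $D\Psi_t$ lie in $[1-\alpha,3K]$. So $\Psi$ is an isotopy, of speed at most $30K\max_j\ell_j$. On $P_j$, the derivative of $\Psi_1\circ\Phi_1$ is $K(1+\alpha)I$.

\emph{Conclusion.} Let $F$ be the concatenation of $G$, $\Phi$ and $\Psi$, and put $c=(1+\alpha)\bar c$. Then $\kappa_{F_t}\le(1+C\delta)(1-\alpha)^{-2}\le1+K^{-1}$, which is (a). Parts (b) and (d) follow from \eqref{e:Omega}, \eqref{e:G} and the bounds in Steps 2 and 3.

For (c), let $z\in S$. In the first case of \eqref{e:alt},
\[
\kappa_{F_1}(z)\le\frac{1+C\delta}{K(1+\alpha)}\le\frac1K,\qquad W_{F_1}(z)\le\big(K(1+\alpha)\big)^{d-q}\bar c(z)\le K^{d-q}c(z).
\]
In the second case $\kappa_{F_1}(z)\le4\delta\le1/K$, and
\[
W_{F_1}(z)\le C(KM^3/\delta)^d\delta^{d+1}c(z)\le CK^nM^{-n}c(z)\le K^{d-q}c(z).\qedhere
\]
\end{proof}

\subsection{Compact sets}
We now iterate the expansion step. The measure $\nu$ below is needed only for the passage to open sets.

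\begin{theorem}\label{t:compact}
Let $0<\eta\le1$ and $\Lambda\ge1$. Let $A\subset\R^n$ be compact with $|A|<\rho^n$, where $\rho>0$, and let $\nu$ be a measure. There is an isotopy $F$ of $\R^n$ of speed at most $C(n,\eta)\Lambda\rho$ such that
\[
\kappa_{F_t}\le1+\eta\ \text{ on }\R^n,\qquad\kappa_{F_1}\le\frac{1+\eta}\Lambda\ \text{ on }A,\qquad\int J_F^*\,d\nu\le C'(n,\eta,\Lambda)\,\nu(\R^n).
\]
\end{theorem}

\begin{proof}
Take $K_0=K_0(n,\eta)$ so large that Proposition \ref{p:step} applies for $K\ge K_0$ and $e^{4/K_0}\le1+\eta$. We may assume that $\Lambda\ge K_0$. Write $\Lambda=K_1\cdots K_k$, where $K_j=2^jK_0$ for $j<k$ and $K_0\le K_k\le2^kK_0^2$. Put $\Lambda_j=K_1\cdots K_j$ and $\Lambda_0=1$. Note that $\prod_j(1+2/K_j)\le1+\eta$.

We use the parameters in the order $K_k,K_{k-1},\dots,K_1$. Before the step with parameter $K_j$ we have a compact set $S_j$, a continuous function $\lambda_j:S_j\to[1,\Lambda_j]$, and a measure $\nu_j$. Initially $S_k=A$, $\lambda_k=\Lambda$ and $\nu_k=\nu$.

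Apply Proposition \ref{p:step} with $K_j$ to the set $S_j$ and the two measures $\lambda_j^q\one_{S_j}\,dx$ and $\nu_j$. The value of $\rho$ for this step is specified below. Call the resulting isotopy $F^j$. Define $\lambda_{j-1}$ on $F_1^j(S_j)$ by
\[
\lambda_{j-1}\circ F_1^j=\lambda_j\,\kappa_{F_1^j}\le\Lambda_{j-1},
\]
and put $S_{j-1}=\{\lambda_{j-1}\ge1\}$ and $\nu_{j-1}=(F_1^j)_*(J^*_{F^j}\nu_j)$. A change of variables gives
\[
\int_{S_{j-1}}\lambda_{j-1}^q\le\int_{S_j}\lambda_j^q\,W_{F_1^j}\le\Big(1+\frac2{K_j}\Big)K_j^{1/2}\int_{S_j}\lambda_j^q .
\]
Since $\int_{S_k}\lambda_k^q=\Lambda^n\Lambda_k^{-1/2}|A|$, induction yields
\[
|S_j|\le\int_{S_j}\lambda_j^q<2\Lambda^n\Lambda_j^{-1/2}\rho^n .
\]
We use the right-hand side as the bound for $|S_j|$ in Proposition \ref{p:step}.

Let $F$ be the concatenation of $F^k,\dots,F^1$. Since $K_j\le2^jK_0^2$ and $\Lambda_j\ge2^{j(j-1)/2}$, its speed is at most
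\[
4\Lambda\rho\sum_{j=1}^kK_j^N\Lambda_j^{-1/(2n)}\le C(n,\eta)\Lambda\rho .
\]
Also $\kappa_{F_t}\le\prod_j(1+1/K_j)\le1+\eta$, and $\int J_F^*\,d\nu\le\nu_0(\R^n)\le\nu(\R^n)\prod_j2K_j^N$.

Finally, follow a point of $A$. As long as it stays in the sets $S_j$, the value of $\lambda_j$ is at least $\Lambda$ times the value of $\kappa$ for the map applied so far. At some stage this value is at most $1$, either because the point leaves these sets or because $\lambda_0\le\Lambda_0=1$. The remaining steps multiply $\kappa$ by at most $1+\eta$. Hence $\kappa_{F_1}\le(1+\eta)/\Lambda$ on $A$.
\end{proof}

\subsection{Open sets}
The boundary of $U$ may have large measure, so we cannot simply apply Theorem \ref{t:compact} to $\overline U$. We exhaust $U$ instead.

\begin{proof}[Proof of Theorem \ref{t:main}]
Fix $\Lambda\ge1$. Put $A_i=\{x\in U:\dist(x,U^c)\ge1/i\}$. Let $C_i$ and $C_i'$ be the constants in Theorem \ref{t:compact} for $\eta=2^{-i}$. Put $\rho_1=2|U|^{1/n}$. For $i\ge2$, choose $\rho_i>0$ so small that $C_i\rho_i\le2^{-i}\rho_1$ and that $2^iiC_i\Lambda\rho_i$ is less than a small constant depending only on $n$.

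We construct diffeomorphisms $g_i$ of $\R^n$ and increasing open sets $V_i$ with compact closure in $U$, starting with $g_0=\mathrm{id}$ and $V_0=\emptyset$. They will satisfy
\begin{equation}\label{e:exhaust}
\kappa_{g_i}\le\prod_{l=1}^i(1+2^{-l})^2<8,\qquad|g_i(U\setminus V_i)|<\rho_{i+1}^n,
\end{equation}
and $V_i\supset A_{2i+2}$ for $i\ge1$.

Given $g_{i-1}$ and $V_{i-1}$, choose $V_i$ so large that Lebesgue measure $\nu$ on $g_{i-1}(U\setminus V_i)$ has mass less than $\rho_{i+1}^n/(2C_i')$. Apply Theorem \ref{t:compact} to $\nu$ and $A=g_{i-1}(\overline{V_i}\setminus V_{i-1})$, with $\eta=2^{-i}$ and $\rho=\rho_i$. Call the isotopy $F$.

If $i=1$, put $\theta\equiv1$. If $i\ge2$, then $\dist(A,g_{i-1}(A_i))\ge1/(16i)$, because $V_{i-1}\supset A_{2i}$ and $g_{i-1}^{-1}$ is $8$-Lipschitz. In that case take a smooth $\theta:\R^n\to[0,1]$ with $\theta=1$ on $A$, $\theta=0$ on $g_{i-1}(A_i)$, and $|\nabla\theta|\le Ci$. By the choice of $\rho_i$, Lemma \ref{l:time} applies with $\tau=2^{-i-2}$. Put $g_i=F_1^\theta\circ g_{i-1}$. Then \eqref{e:exhaust} holds, and
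\[
\kappa_{F_1^\theta}\le(1+2^{-i})^2/\Lambda\ \text{ on }A,\qquad|g_i-g_{i-1}|\le C_i\Lambda\rho_i .
\]

For $i\ge2$ we have $g_i=g_{i-1}$ on $A_i$. So the sequence is eventually constant on each compact subset of $U$, and its limit $g$ is smooth on $U$. It satisfies $|g(x)-g(y)|\ge|x-y|/8$, so it is an embedding. Each point of $U$ lies in some $\overline{V_i}\setminus V_{i-1}$, which gives $\kappa_g\le8/\Lambda$ on $U$. Moreover,
\[
|g(x)-x|\le\Lambda\sum_iC_i\rho_i\le C\Lambda|U|^{1/n}.
\]
Thus $f=8g/\Lambda$ is an expanding embedding of $U$, and $|f(x)|\le8|x|/\Lambda+C|U|^{1/n}$, with $C$ independent of $\Lambda$. Since $U$ is bounded, taking $\Lambda$ large completes the proof.
\end{proof}

\section{Applications}\label{s:app}

\subsection{Thick embeddings}
An embedding of a graph or simplicial complex has \emph{thickness} at least $1$ if the images of disjoint simplices are at distance at least $1$. Following Kolmogorov and Barzdin, one asks how much space such an embedding requires; see \cite{GG}. Space can be measured by the volume of the unit neighborhood of the image, or by the size of a ball containing it. The two measurements agree up to a constant, even within a fixed isotopy class.

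\begin{corollary}\label{c:thick}
Let $Y\subset\R^n$ be nonempty and compact, and let $V$ be the volume of its closed unit neighborhood $Y_1$. There is a diffeomorphism $h$ of $\R^n$, isotopic to the identity, such that $h(Y_1)$ lies in a ball of radius $CV^{1/n}$ and
\[
|h(x)-h(y)|\ge\min\{|x-y|,1\}\qquad\text{for all }x\in Y,\ y\in\R^n .
\]
In particular, $h$ takes an embedding of thickness at least $1$ with image $Y$ to an embedding of thickness at least $1$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{t:compact} to $A=Y_1$, with $\eta=1$, $\rho=2V^{1/n}$ and $\Lambda$ large depending on $Y$. Put $h=2F_1/\Lambda$. Then $\kappa_h\le1$ on $Y_1$, and $h(Y_1)$ lies in a ball of radius $CV^{1/n}$.

The preimage of the segment $[h(x),h(y)]$ is a path from $x$ to $y$. It has an initial arc in $\overline B(x,1)\subset Y_1$ of length at least $\min\{|x-y|,1\}$, and $h$ does not shorten this arc.
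\end{proof}

\begin{thebibliography}{99}

\bibitem{ACP} G.~Alberti, M.~Cs\"ornyei and D.~Preiss, Structure of null sets in the plane and applications, in \emph{European Congress of Mathematics}, Eur. Math. Soc., Z\"urich, 2005, 3--22.

\bibitem{AM} G.~Alberti and A.~Marchese, On the differentiability of Lipschitz functions with respect to measures in the Euclidean space, \emph{Geom. Funct. Anal.} 26 (2016), 1--66.

\bibitem{BSS} R.~Basu, V.~Sidoravicius and A.~Sly, Bi-Lipschitz expansion of measurable sets, arXiv:1411.5673.

\bibitem{Br} Y.~Brenier, Polar factorization and monotone rearrangement of vector-valued functions, \emph{Comm. Pure Appl. Math.} 44 (1991), 375--417.

\bibitem{DR} G.~De Philippis and F.~Rindler, On the structure of $\mathcal A$-free measures and applications, \emph{Ann. of Math.} 184 (2016), 1017--1039.

\bibitem{EM} S.~Eriksson-Bique and M.~Murugan, On the energy image density conjecture of Bouleau and Hirsch, arXiv preprint, October 2025.

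\bibitem{FK} J.~Fischer and O.~Kneuss, Bi-Sobolev solutions to the prescribed Jacobian inequality in the plane with $L^p$ data, arXiv:1408.1587.

\bibitem{Ga} A.~G\'asp\'ar, Solution of Laczkovich's Lipschitz mapping problem, arXiv:2610.38834.

\bibitem{GG} M.~Gromov and L.~Guth, Generalizations of the Kolmogorov--Barzdin embedding estimates, \emph{Duke Math. J.} 161 (2012), 2549--2603.

\bibitem{Gu1} L.~Guth, The width-volume inequality, \emph{Geom. Funct. Anal.} 17 (2007), 1139--1179.

\bibitem{Gu2} L.~Guth, Volumes of balls in Riemannian manifolds and Uryson width, \emph{J. Topol. Anal.} 9 (2017), 195--219.

\bibitem{LL} J.-M.~Lasry and P.-L.~Lions, A remark on regularization in Hilbert spaces, \emph{Israel J. Math.} 55 (1986), 257--266.

\bibitem{Mo} J.-J.~Moreau, Proximit\'e et dualit\'e dans un espace hilbertien, \emph{Bull. Soc. Math. France} 93 (1965), 273--299.

\bibitem{St} E.~M.~Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.

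\end{thebibliography}

\end{document}
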